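\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\inj}{\hookrightarrow}
\DeclareMathOperator{\GL}{GL}
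\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\res}{res}

\title{Mod $p$ Eisenstein series on the Fargues--Fontaine curve and admissible representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and let $\rho$ be a generic direct sum of $n$ mod $p$ characters of $G_K$. We attach to $\rho$, by a purely local construction, a bounded complex $\pi(\rho)$ of smooth representations of $\GL_n(K)$ with admissible cohomology, and likewise for every inner form. These complexes are the stalks of a Hecke eigensheaf, so Scholze's functor takes $\pi(\rho)$ to a multiple of $\rho$. We compute the multivariate $(\varphi,\Gamma)$-module of $\pi(\rho)$, defined by derived Whittaker coinvariants. Away from the diagonals it corresponds to an external product of all the exterior powers of $\rho$. For $\GL_3(\Qp)$ we deduce that $\pi(\rho)$ has a supersingular constituent. The construction uses the mod $p$ cohomology of Laumon spaces on the Fargues--Fontaine curve, whose finiteness we prove by a Fourier transform on Banach--Colmez spaces.
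\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $K$ be an extension of $\Qp$ of degree $d$, and let $\F$ be a finite field of characteristic $p$. Colmez \cite{Col} used $(\varphi,\Gamma)$-modules to pass in both directions between representations of $\GL_2(\Qp)$ and of $G_{\Qp}$. Multivariate $(\varphi,\Gamma)$-modules arose in an attempt to do the same in higher rank. Breuil \cite{Br} and Z\'abr\'adi \cite{Zab} defined functors from representations of $\GL_n$ to $(\varphi,\Gamma)$-modules in one and in several variables. Carter, Kedlaya and Z\'abr\'adi \cite{CKZ} used Drinfeld's lemma to identify modules in several variables with representations of powers of $G_K$. The representation attached to $\rho\colon G_K\to\GL_n(\F)$ should yield $\rho$ under Scholze's functor \cite{Sch2}, and all the exterior powers of $\rho$ under a functor of Colmez type \cite{BH,BHHMS}.

What has been lacking is a local construction in the other direction. For upper triangular $\rho$ and $K=\Qp$, Breuil and Herzig \cite{BH} built the part of the expected representation which is made of principal series. For $n\ge3$, as far as we know, the remaining part has been accessible only through global cohomology. Even for $n=d=2$, the recent candidate in \cite{BHHKMSS} for the supersingular constituent is only a representation of upper triangular matrices. In this paper we give a local construction for all $n$ and all $K$ when $\rho$ is a sum of characters.

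\subsection{Main results}

Let $\rho=\rho_1\oplus\dots\oplus\rho_n$ with $\rho_k\colon G_K\to\F^\times$, and let $\omega$ be the mod $p$ cyclotomic character. We call $\rho$ \emph{generic} if
\[
\prod_{k=1}^{n-1}(\rho_k/\rho_{k+1})^{(p-1)r_k}\neq1\quad\text{for all integers $0\le r_k\le k$, not all zero.}
\]
Let $E$ be a semistable bundle of rank $n$ on the Fargues--Fontaine curve. Then $G_E=\Aut(E)$ is an inner form of $\GL_n(K)$, and every inner form arises in this way. For $\theta\in\Z^n$, the \emph{Laumon space} $\cQ_\theta(E)$ classifies chains of subsheaves $M_1\subset\dots\subset M_n=E$, with $M_k$ of rank $k$ and of a degree prescribed by $\theta$. The $\rho_k$ define a rank one local system $\chi$ on it. We put
\[
\pi_{E,\theta}=R\Gamma_{\text{\'et}}(\cQ_\theta(E),\chi)[2h(\theta)],\qquad \pi_E(\rho)=\bigoplus_\theta\pi_{E,\theta};
\]
see Definition~\ref{laumon}. We omit $E$ from the notation when $E=\cO^n$.

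\begin{thm}[see Theorem~\ref{admissible} and Proposition~\ref{finite}]\label{main1}
Each $\pi_{E,\theta}$ is a bounded complex of smooth $\F$-representations of $G_E$ with admissible cohomology. If $\rho$ is generic, then all but finitely many $\pi_{E,\theta}$ vanish, so $\pi_E(\rho)$ is also such a complex.
\end{thm}

\begin{thm}[see Theorem~\ref{hecke}]\label{main2}
The $\pi_E(\rho)$ are the stalks of a sheaf on $\Bun_n$ which is an eigensheaf, with eigenvalue $\rho$, for the standard Hecke operator. In particular, Scholze's derived functor takes $\pi(\rho)$ to $\rho\otimes\pi_{\cO(1/n)}(\rho)$.
\end{thm}

Let $N\subset\GL_n(K)$ be the upper unipotent subgroup, written as an increasing union of compact open subgroups $N_k$. Let $\Spa(A,A^+)$ be a totally disconnected perfectoid space, and let $\psi\colon N\to 1+A^{\flat\circ\circ}$ be a character which is generic at every point. For a complex $\pi$ of smooth representations, put
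\begin{equation}\label{defD}
\bD(\pi)_\psi=\varinjlim_k R\Gamma(N_k,\pi\otimes_\F(A^+/p)(\psi)),
\end{equation}
where the transition maps are corestrictions. We regard this as a complex of almost modules. As $\psi$ varies, we get a sheaf which is equivariant for the diagonal torus. For $K=\Qp$, the space of generic characters is the product of $n-1$ punctured perfectoid discs considered in \cite{CKZ}, and the torus acts through the partial Frobenii $\varphi_\alpha$ and the groups $\Gamma_\alpha$. Thus $\bD(\pi)$ is a multivariate $(\varphi,\Gamma)$-module in the sheaf-theoretic sense. For any $K$, it descends to the space $(\Div^d)^{n-1}$ of tuples $(D_1,\dots,D_{n-1})$ of divisors of degree $d$.

For a dominant weight $\lambda$, let $V_\lambda$ be the Weyl module and put $b(\lambda)=\sum_i(i-1)\lambda_i$. Let $\delta=(n-1,\dots,1,0)$.

\begin{thm}[see Theorem~\ref{CS}]\label{main3}
Let $\lambda_1,\dots,\lambda_m$ be dominant weights with last entry $0$ and sum $d\delta$. Map the locus of distinct points $(x_1,\dots,x_m)$ in $(\Div^1)^m$ to $(\Div^d)^{n-1}$ by $D_i=\sum_j(\lambda_{j,i}-\lambda_{j,i+1})x_j$. The pullback of $\bD(\pi(\rho))$ is concentrated in degree $0$. It is a successive extension of the line bundles attached to the characters occurring in the $G_K^m$-representation
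\[
\mathop{\boxtimes}_{j=1}^m V_{\lambda_j}(\rho)\otimes\omega^{b(\lambda_j)}.
\]
If the $\lambda_j$ are fundamental, that is, if $\sum D_i$ has no multiple point, then the pullback is isomorphic to the sheaf attached to
\[
\mathop{\boxtimes}_{i=1}^{n-1}\bigl(\textstyle\bigwedge^i\rho\otimes\omega^{i(i-1)/2}\bigr)^{\boxtimes d}.
\]
In both statements, the summand $\pi_\theta$ contributes the weight space of weight $\theta$.
\end{thm}

For $\theta=(0,d,\dots,(n-1)d)$, the Laumon space is the set of $K$-points of the flag variety, and $\pi_\theta$ is a principal series. For other weights, the rank of $\bD(\pi_\theta)$ can drop along the diagonals, and principal series cannot account for this. In this way we find supersingular constituents for $\GL_3(\Qp)$, and for $\GL_2(K)$ whenever $K\ne\Qp$ (Corollary~\ref{supersingular}).

\subsection{Laumon spaces and the Fourier transform}

The definition of $\pi_E(\rho)$ transposes Laumon's Eisenstein sheaves \cite{Lau} (see also \cite{BG}) to the Fargues--Fontaine curve, and Theorem~\ref{main2} is the analogue of his result. With coefficients prime to $p$, Eisenstein series on this curve are studied in \cite{Ham,HHS}. Theorem~\ref{main3} is a Casselman--Shalika formula in the spirit of \cite{FGV}. Its proof is a geometric form of the inductive computation of Whittaker coefficients by Gelfand--Tsetlin patterns, as in \cite{BBF}.

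With coefficients of characteristic $p$, we use the six functors of Mann \cite{Man} and their extension to stacks \cite{HaM,HeM}. Two further ingredients are needed. The first is a substitute for the Artin--Schreier sheaf. The space of sections of $\cO(1)$ is the universal cover of $\mu_{p^\infty}$, and we use its tautological character. It is a line bundle, not a local system, and it makes a line bundle of degree $d$ play the role of the canonical bundle.

The second is a finiteness theorem. Perfectoid discs are not cohomologically smooth for these coefficients, so the arguments of \cite{FS} do not apply. We show that Banach--Colmez spaces of large slope do have the required finiteness, because the constant sheaf is the Fourier transform of a skyscraper sheaf. We deduce the same for all Quot spaces. The case of $\Div^1$ was treated by another method in \cite{ALM}. An $\ell$-adic Fourier transform on Banach--Colmez spaces is due to Ansch\"utz and Le Bras \cite{AL}, and a $p$-adic one is anticipated in \cite{GHH}. For Cartier duality in categories of kernels, see \cite{RC}.

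\subsection{Followup questions}

Our results fall short of a correspondence in several respects. We treat only sums of characters. We do not prove that $\pi(\rho)$ is concentrated in degree $0$, that it is independent of the order of the $\rho_k$, or that it occurs in completed cohomology. Also, $\bD$ is a derived and analytic variant of the functors of \cite{Br,Zab}, and we do not compare it with them. We return to these points in Section~\ref{future}.

\section{Notation}

\subsection{Bundles on the curve}

We use \cite[Chapters II and III]{FS} freely.

\begin{nota}
Fix a complete algebraically closed extension $C$ of $K$. All v-stacks are over $*=\Spa C^\flat$. Let $X_S$ be the Fargues--Fontaine curve for $K$ over $S$. Let $\infty$ be the point defined by $C$, and put $\cO(1)=\cO(\infty)$. Let $\Omega$ be the pullback of $\cO(1)$ from the curve for $\Qp$; it has degree $d$.

We write $V\inj V'$ for a map of bundles which is injective over every geometric point of $S$. It is an \emph{elementary modification} at $x\in\Div^1(S)$ if the cokernel is a line bundle on $x$. Let $\bH(V)$ be the v-sheaf of sections of $V$, and let $\bE(V)$ be the v-stack of $V$-torsors. Between bundles, $\Hom$ denotes the sheaf of homomorphisms, so $\bE(\Hom(V',V))$ classifies extensions of $V'$ by $V$. Let $\mathbf P_e(V)$ classify maps $L\inj V$ from line bundles of degree $e$. It is proper and spatial over $S$.

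A representation $\sigma$ of $G_K$ defines a local system $\sigma(x)$ on $\Div^1$. Given $\chi\colon K^\times\to\F^\times$ and a line bundle $L$ of degree $e$, let $\chi(L)$ be the local system attached to the $K^\times$-torsor $\mathrm{Isom}(\cO(e),L)$. It is multiplicative in $L$. We identify characters of $K^\times$ and of $G_K$ by local class field theory, normalized so that $\chi(x)=\chi(\cO(-x))$.
\end{nota}

\begin{lem}\label{chain}
Let $S$ be strictly totally disconnected, let $V$ be a bundle of rank $r$ on $X_S$, and let $x\in\Div^1(*)$. For all large $a$, there is a map $\cO(-a)^r\inj V$ which is a composite of elementary modifications at $x$.
\end{lem}
\begin{proof}
Over a geometric point this holds because $V$ is trivial away from $x$. Chains of elementary modifications form an iterated projective bundle, on which the semistability of the first term is an open condition. So a chain with semistable first term exists locally on $S$. A semistable bundle of slope $-a$ on $X_S$ is isomorphic to $\cO(-a)^r$.
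\end{proof}

\begin{lem}\label{flatten}
Let $u\colon V\to V'$ be a map of bundles on $X_S$. The locus in $S$ where the kernel has rank $\ge r$ is closed. Within the locus of rank $r$, the locus where the kernel has degree $\ge e$ is closed. Where the rank and degree are constant, the kernels form a subbundle of $V$.
\end{lem}
\begin{proof}
The first locus is defined by the vanishing of an exterior power of $u$. Over the locus of rank $r$, consider the closed subspace of $\mathbf P_e(\bigwedge^rV)$ on which $L\to\bigwedge^{r-1}V\otimes V'$ vanishes. It is proper, and its image is the locus of degree $\ge e$. Over the locus of degree $e$ it is bijective on geometric points, hence an isomorphism \cite[Lemma 12.5]{Sch1}. There $L$ is the Pl\"ucker line of the required subbundle.
\end{proof}

\subsection{Laumon stacks}

\begin{defn}\label{laumon}
For $\theta\in\Z^n$, let $\cQ_\theta$ be the stack of chains of bundles
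\[
0=M_0\inj M_1\inj\dots\inj M_n,\qquad \operatorname{rank}M_k=k,\quad \deg M_k-\deg M_{k-1}=(k-1)d-\theta_k .
\]
It maps to $\Bun_n$ via $M_n$, and $\cQ_\theta(E)$ denotes the fibre over $E$. Put $\chi_k=\rho_k\omega^{n-k}$, and
\[
\chi=\bigotimes_{k=1}^n\chi_k(\det M_k\otimes\det M_{k-1}^{-1}),\qquad h(\theta)=-\sum_{k=1}^{n-1}\deg M_k .
\]
\end{defn}

For a bundle $B$ on $X_S$, let $\Quot(B)$ classify maps $A\inj B$ with $A$ of the same rank as $B$. The part of colength $a$ is closed in a bounded Beilinson--Drinfeld Grassmannian over $S\times\Div^a$, so it is proper and spatial over $S$ \cite[\S VI.2]{FS}.

\begin{lem}\label{proper}
The map $\cQ_\theta\to\Bun_n$ is proper and representable in spatial diamonds.
\end{lem}
\begin{proof}
It suffices to treat one step $M\inj E$, of corank one and fixed degree. This determines a nonzero map $\sigma\colon E\to\det E\otimes\det M^{-1}$, that is, a point of some $\mathbf P_e(E^\vee)$. Locally on $\mathbf P_e(E^\vee)$, choose $\ell\colon\cO(-m)\to E$ with $\sigma\ell\ne0$. Then $M\mapsto M\oplus\cO(-m)$ identifies the possible $M$ with the points $A$ of $\Quot(E)$ which have the same divisor as $\sigma\ell$, contain $\im\ell$, and satisfy $\sigma(A)\subset\im(\sigma\ell)$. These are closed conditions.
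\end{proof}

\section{Six functors with coefficients in $\cO^+/p$}

In this section we state the results we use from \cite{Man,HaM,HeM} and prove two formal lemmas.

\subsection{Recollections}

Let $\cD(Y)=\cD^a_\square(\cO_Y^+/p)$, with unit $\one$. Here $\cO^+/p=\cO^{\flat+}/\varpi$ for $\varpi=p^\flat\in C^\flat$. Fix an embedding $\F\to\cO_C/p$. An $\F$-local system $\mathbb L$ gives the object $\mathbb L\otimes_\F\cO^+/p$, which we also call $\mathbb L$. When the base is clear, we write $R\Gamma_c(Y,-)$ for the $!$-pushforward to the base.

\begin{enumerate}
\item[(F1)] The categories $\cD(Y)$ satisfy v-descent. The functors $f_!$ satisfy base change and the projection formula, and $f_!=f_*$ for proper $f$ \cite[Theorems 1.2.1 and 1.2.4]{Man}. They exist for Mann's bdcs maps, and extend to a class of maps of stacks which is stable under composition and base change and is local on the source for suave covers \cite[Theorem 3.4.11 and \S4.7]{HeM}.

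\item[(F2)] Spaces over $S$ are the objects of a $2$-category of \emph{kernels}, with morphism categories $\cD(Y\times_SY')$ and composition by convolution. An object of $\cD(Y)$ is \emph{suave} if it is a left adjoint as a morphism $Y\to S$. The map $Y\to S$ is \emph{suave} if $\one$ is. This is cohomological smoothness without the invertibility of the dualizing complex. Suave maps are stable under composition and base change, and the condition is v-local on the target. Suave objects are stable under proper pushforward and under tensoring with dualizable objects. The suave objects of $\cD(S)$ are the dualizable ones \cite[\S\S4.1, 4.4, 4.5]{HeM}.

\item[(F3)] \'Etale maps, and smooth maps of adic spaces over $\Qp$, are suave \cite[Theorems 1.2.6 and 1.2.8]{Man}. If $f$ is a torsor under a vector bundle of rank $r$ on the untilt $x\in\Div^1(S)$, then the trace gives $f_!\one\simeq\omega(x)^{-r}[-2r]$. We call such a map an \emph{affine bundle}.

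\item[(F4)] For a $p$-adic Lie group $G$, the map $BG\to*$ is suave, and sheaves on $BG$ are smooth representations. If $G$ is compact and torsion-free, the map is cohomologically proper and its pushforward is group cohomology \cite{HaM}. Hence if $G$ is an increasing union of such open subgroups $G_k$, then $R\Gamma_c(BG,-)=\varinjlim_k R\Gamma(G_k,-)$. In particular $R\Gamma_c(B\Qp,\one)=\one[-1]$.

\item[(F5)] All the functors lift to Frobenius modules. Overconvergent \'etale $\F_p$-sheaves embed fully faithfully in Frobenius modules, and the embedding is an equivalence on dualizable objects \cite[Theorem 1.2.7 and \S3.9]{Man}. Its right adjoint recovers \'etale cohomology from $\cO^+/p$-cohomology. We call an invertible Frobenius module a \emph{twist}. Locally it is a shift of an $\F_p$-local system of rank one.
\end{enumerate}

For a closed substack $i$ with open complement $j$, there is an excision triangle $j_!j^*\to\mathrm{id}\to i_*i^*$. Indeed, over a totally disconnected space, a closed generalizing subset is an intersection of open and closed subsets. Every stratification below is exhausted by open substacks which are finite unions of strata. So $R\Gamma_c$ vanishes if it vanishes on each stratum.

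\begin{rmk}
The functor $f_!$ is defined for all the maps we use. For representable maps, the point to check is $p$-boundedness \cite[\S3.5]{Man}, which is a bound on $p$-cohomological dimension. It holds for Banach--Colmez spaces and their projectivizations, since these are built from affine bundles by taking subspaces, torsors under $p$-adic Lie groups, and free quotients by such groups. It holds for $\Quot(B)\to S\times\Div^a$, whose geometric fibres are finite unions of Schubert cells. Hence it holds in Lemma~\ref{proper}.

The stack $\bE(V)$ has the representable suave chart $\bE(V(-a\infty))$ for $a$ large. By Lemma~\ref{chain}, the stack $\Bun_r$ has suave charts which are iterated projective bundles over $B\GL_r(K)$.
\end{rmk}

\subsection{Two formal lemmas}

\begin{lem}\label{descent}
Let $Z'\xrightarrow{h}Z\xrightarrow{g}Y\xrightarrow{f}S$ be maps such that $fg$ is suave and $gh$ is suave and surjective. Then $f$ is suave.
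\end{lem}
\begin{proof}
For a map $u$ to $S$, consider the base change transformation $\beta_f\colon f^*u^!\to u^!f^*$, where we use the same letters for maps and their pullbacks. It is an isomorphism if $f$ is suave. Conversely, $f$ is suave if $\beta_f$ is an isomorphism for $u=f$ \cite[\S\S4.4, 4.5]{HeM}.

Both $\beta_{fg}=\beta_g\circ g^*\beta_f$ and $\beta_{gh}=\beta_h\circ h^*\beta_g$ are isomorphisms. So on objects pulled back from $S$, the map $h^*\beta_g$ has a right inverse and a left inverse. It follows that $h^*g^*\beta_f$ is an isomorphism. Since $(gh)^*$ is conservative, so is $\beta_f$.
\end{proof}

\begin{lem}\label{acyclic}
If $f$ is an affine bundle or a torsor under some $\bE(V)$, then $f_!$ takes twists to twists.
\end{lem}
\begin{proof}
The question is v-local on the target. Affine space has no nontrivial abelian covers of degree prime to $p$, so a twist on it comes from the base and (F3) applies. A twist on $BK^r$ also comes from the base, and (F4) applies.

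For $\bE(V)$, Lemma~\ref{chain} gives composites of affine bundles
\[
\bE(V)\xleftarrow{\ g\ }\bE(\cO(-a)^r)\longrightarrow\bE(\cO^r)=BK^r .
\]
For a twist $F$ on $\bE(V)$, the right-hand map shows that $f_!g_!g^*F$ is a twist. Since $g_!\one$ is a twist pulled back from the base, $f_!F$ is a twist too.
\end{proof}

\section{A Fourier transform for Banach--Colmez spaces}

In this section we construct the exponential line bundle and prove its orthogonality relations. We deduce that $\bH(V)$ is suave when $V$ is sufficiently positive (Corollary~\ref{BCsuave}).

\subsection{The exponential line bundle}

Let $\tG=1+\cO^{\flat\circ\circ}$. This is the space of sections of $\cO(1)$ on the curve for $\Qp$, so $\bH(\Omega)=K\otimes_{\Qp}\tG$.

\begin{defn}
The trace of $K/\Qp$ gives a character $\bH(\Omega)\to\tG\to(\cO^+/p)^\times$. This defines a multiplicative line bundle $\Psi$ on $\bE(\Omega)=B\bH(\Omega)$. For $s\colon V\to\Omega$, let $\Psi_s$ be its pullback to $\bE(V)$. It is multiplicative in $s$ as well. For $x\in\Div^1(S)$, let $\cL_x$ be the pullback of $\Psi$ to the affine line $\A^1_x=H^0(\Omega(x)/\Omega)$ along the connecting map.
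\end{defn}

The next lemma is a form of the Amice transform; compare \cite{Col}.

\begin{lem}\label{amice}
Let $S$ be totally disconnected, and put $R=\cO^{\flat+}(S)/\varpi$. Functorially in $S$,
\[
R\Gamma_c(\tG_S,\one)\simeq C_c^\infty(\Qp,R)[-1],
\]
and translation by $u\in\tG(S)$ acts as multiplication by the function $b\mapsto u^{-b}$.
\end{lem}
\begin{proof}
The space $\tG$ is a perfectoid open disc with coordinate $z=1+X$. Let $\xi,\xi'\in C^\flat$ with $0<|\xi|<|\xi'|<1$. By excision, $R\Gamma_c$ of the open disc of radius $|\xi|$ is the fibre of the restriction map from the closed disc of radius $|\xi'|$ to the annulus $|\xi|\le|X|\le|\xi'|$. Both are affinoid perfectoid, so this fibre is $\bigoplus_iR\,(X/\xi)^i[-1]$, with $i$ running over the negative elements of $\Z[1/p]$. Letting $|\xi|\to1$, we get $\bigoplus_iRX^i[-1]$ in the almost category. Translations act by substitution.

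Put $z_k=z^{1/p^k}=1+X_k$. Our module is the union of the modules $R[X_k^{\pm1}]/R[X_k]$. To an element $f$ of the $k$-th one, attach the function
\[
b\mapsto\res_{X_k}(f\,z^b\,dz_k/z_k)\qquad(b\in p^{-k}\Z_p).
\]
This sends $X_k^{-j-1}$ to $\binom{p^kb-1}{j}$, so it is an isomorphism onto $C^\infty(p^{-k}\Z_p,R)$ by Mahler's theorem. By Lucas's congruence, passing from $k$ to $k+1$ is extension by zero. Since $u^{1/p^k}-1$ is nilpotent in $R$, the residue is invariant under $z\mapsto uz$. This gives the last assertion.
\end{proof}

\begin{lem}\label{basic}
We have $R\Gamma_c(\A^1_x,\cL_x)=0$ in $\cD(S)$.
\end{lem}
\begin{proof}
The curve for $K$ is finite \'etale over the curve for $\Qp$. So the trace identifies $(\A^1_x,\cL_x)$ with the same pair for the image of $x$, and we may assume $K=\Qp$. Working locally, we may assume that $S$ is totally disconnected, that $x$ is the divisor of $t\in\tG(S)$, and that some $t'\in\tG(S)$ has no common zero with $t$.

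The line bundle $\cL_x$ is attached to the $\tG$-torsor $\bH(\cO(2))\to\A^1_x$. The map $(u,v)\mapsto tu+t'v$ identifies $\bH(\cO(2))$ with $\tG^2/\Qp(t',-t)$. Hence $\A^1_x=\tG/\Qp t$, and $\cL_x$ is the descent of the trivial bundle along the character of $\Qp$ defined by $t'$ or by its inverse.

By (F4) and Lemma~\ref{amice}, our complex is a shift of the direct limit over $k$ of the complexes
\[
C_c^\infty(\Qp,R)\xrightarrow{\ (w_b-1)^{1/p^k}\ }C_c^\infty(\Qp,R).
\]
Here $w_b=(t')^{\pm1}t^{\pm b}$ in multiplicative notation, for a fixed choice of signs. There is no geometric point at which $w_b=1$. So for $b$ in a compact open set $Z$, all the elements $w_b-1$ divide a single power $\varpi^c$. On functions supported in $Z$, the cohomology of the $k$-th complex is therefore killed by $\varpi^{c/p^k}$. The limit is almost zero.
\end{proof}

\begin{prop}\label{orth}
Let $V$ be a bundle of rank $r$ on $X_S$, and let $s\colon V\to\Omega$.
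\begin{enumerate}
\item[(a)] Let $A\in\Div^a(S)$, and let $g\colon\bE(V)\to\bE(V(A))$ be the natural map. Then $g_!\Psi_s$ is supported over the closed locus of $S$ where $s$ extends to a map $s'\colon V(A)\to\Omega$. Over this locus $\Psi_s=g^*\Psi_{s'}$. If $A=x_1+\dots+x_a$, then $g_!\one=\bigotimes_j\omega(x_j)^{-r}[-2ar]$.
\item[(b)] The complex $R\Gamma_c(\bE(V),\Psi_s)$ vanishes on the locus where $s\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Locally for the v-topology, $A$ is a sum of points. By induction we may assume that $A=x$. Then $g$ is an affine bundle under $H^0(V(x)/V)$. Where $s$ does not extend, it induces a surjection $H^0(V(x)/V)\to\A^1_x$. Locally on the target of $g$, the bundle $\Psi_s$ is the pullback of $\cL_x$ along this surjection, tensored with a line bundle from the target. So Lemma~\ref{basic} gives the vanishing. The last assertion is (F3).

(b) The locus $s\ne0$ is covered by the open sets where $s$ does not vanish at a fixed point $x\in\Div^1(*)$. Apply (a) with $A=x$.
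\end{proof}

\subsection{Fourier inversion and suaveness}

\begin{thm}\label{fourier}
Let $K=\Qp$, $\bH=\bH(\cO(2))$ and $\bE=\bE(\cO(-1))$. The line bundle $\mathcal P$ on $\bE\times\bH$ whose fibre over $s\in\bH$ is $\Psi_s$ is an equivalence in the category of kernels over $*$. The map $\bH\to*$ is suave, and $R\Gamma_c(\bH,\one)$ is a twist.
\end{thm}
\begin{proof}
We claim that the pushforward of $\mathcal P$ to either factor is supported at the origin, with invertible stalk. For the pushforward to $\bH$, this follows from Proposition~\ref{orth}(b) and Lemma~\ref{acyclic}.

For the other one, write $\bE=\A^1/\Qp$, using the sequence $0\to\cO(-1)\to\cO\to\cO_\infty\to0$. Let $q\colon\bH\to\A^1$ be evaluation at $\infty$, and put $\cL=\cL_\infty$. The pullback of $\mathcal P$ to $\A^1\times\bH$ has fibre $\cL(c\,q(s))$ at $(c,s)$. The map $q$ is the $\tG$-torsor which defines $\cL$. So Lemma~\ref{amice} and descent identify $q_!\one[1]$ with the pushforward to the $a$-line of the line bundle $\cL(ba)$ on $\{(b,a)\}=\underline{\Qp}\times\A^1$.

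Thus, after pullback to the $c$-line, the sheaf we want is the pushforward of $\cL((b+c)a)[-1]$ along the variables $a$ and $b$. By Lemma~\ref{basic}, pushing forward along $a$ leaves an invertible sheaf on the locus $b+c=0$. This locus maps isomorphically onto the closed subspace $\underline{\Qp}$ of the $c$-line, which is the preimage of $0\in\bE$. This proves the claim. The stalk at the origin is $R\Gamma_c(\bH,\one)$, which is therefore a twist.

Since $\mathcal P$ is multiplicative in each variable, the two convolutions of $\mathcal P$ with its dual line bundle are the pullbacks of these two sheaves along the difference maps. Each is thus the identity kernel tensored with an invertible object of $\cD(*)$. So $\mathcal P$ is an equivalence.

The skyscraper sheaf at $0\in\bE$ is suave, because $*\to\bE$ is proper. Its composite with $\mathcal P$ is the constant sheaf on $\bH$. The composite of a left adjoint with an equivalence is a left adjoint, so $\bH\to*$ is suave.
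\end{proof}

\begin{cor}\label{BCsuave}
Let $K$ be arbitrary.
\begin{enumerate}
\item[(a)] If $S$ is quasicompact and $V$ is a bundle on $X_S$, then $\bH(V(m))\to S$ is suave for all large $m$.
\item[(b)] If $V$ is a bundle on $X_*$ with all slopes at least $2d$, then $R\Gamma_c(\bH(V),\one)$ is a twist.
\end{enumerate}
\end{cor}
\begin{proof}
The space $\bH(\Omega^{\otimes2})$ is the $d$-th power of the space in Theorem~\ref{fourier}, so both conclusions hold for it. Let $V'\inj V''$ be an elementary modification with $V'$ of positive slopes. Then $\bH(V'')$ is an $\bH(V')$-torsor over an affine line. So both conclusions pass from $V'$ to $V''$, by (F2) and Lemma~\ref{acyclic}.

In (a), Lemma~\ref{chain} shows that v-locally $V(m)$ is obtained from a sum of copies of $\Omega^{\otimes2}$ by such modifications. In (b), the same holds for $V$, because $V\otimes\Omega^{\otimes-2}$ is generated by its sections.
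\end{proof}

\section{Admissibility}

In this section we prove Theorem~\ref{main1}.

\subsection{Suaveness of Laumon stacks}

\begin{prop}\label{quot}
For any bundle $B$ of rank $r$ on $X_S$, the map $\Quot(B)\to S$ is suave.
\end{prop}
\begin{proof}
We may assume that $S$ is quasicompact, and we work near a geometric point $A_0\inj B$ of $\Quot(B)$. The support of $B/A_0$ has finite image in the maximal Hausdorff quotient of $|X_*|$. Choose $x\in\Div^1(*)$ outside this image. Choose disjoint open sets $W_1,W_2\subset|X_*|$ such that $x\in W_1$ and the support lies over $W_2$.

For $m$ large, let $Z$ classify maps $A'\inj B$ such that $A'$ is semistable of rank $r$ and slope $-m$, and $B/A'$ is supported over $W_1\cup W_2$. This is an open substack of $\bH(B(m))^r/\GL_r(K)$. It is suave over $S$ by Corollary~\ref{BCsuave}(a) and (F4). Discarding the part of the modification which lies over $W_1$ defines a map $g\colon Z\to\Quot(B)$.

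Let $Z'$ classify points $A$ of $\Quot(B)$ supported over $W_2$, together with a chain of elementary modifications at $x$ from a semistable bundle $A'$ of slope $-m$ up to $A$. Remembering only $A'$ defines $h\colon Z'\to Z$, and $gh$ is the projection to $A$. This projection is an open part of an iterated projective bundle, so it is suave and open. By Lemma~\ref{chain}, its image contains $A_0$ when $m$ is large. Apply Lemma~\ref{descent} over this image.
\end{proof}

\begin{prop}\label{Qsuave}
The map $\cQ_\theta\to*$ is suave.
\end{prop}
\begin{proof}
The stack of line bundles $M_1$ of fixed degree is $BK^\times$, which is suave. So it suffices to show the following: for a bundle $M$ of rank $r-1$ on $X_S$, the stack $\cY$ of maps $M\inj E$ with $E$ of rank $r$ is suave over $S$.

We may restrict $E$ to a quasicompact open substack of $\Bun_r$. For $m$ large, let $Z\to\cY$ classify maps $\cO(-m)\to E$ such that $M\oplus\cO(-m)\inj E$. Then $Z$ is open in $\bH(E(m))$ and surjects onto $\cY$. By Corollary~\ref{BCsuave}(a), it is a suave cover of $\cY$. Passing to duals shows that $Z$ is also open in $\Quot(M^\vee\oplus\cO(m))$, so it is suave over $S$. Apply Lemma~\ref{descent} with $h=\mathrm{id}$.
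\end{proof}

Let $\Eis_\theta\in\cD(\Bun_n)$ be the pushforward of $\chi[2h(\theta)]$ from $\cQ_\theta$.

\begin{thm}\label{admissible}
For $E$ semistable, $\pi_{E,\theta}$ is bounded with admissible cohomology. The restriction of $\Eis_\theta$ to the open substack $BG_E\subset\Bun_n$ is $\pi_{E,\theta}\otimes_\F\cO^+/p$.
\end{thm}
\begin{proof}
Let $U\subset G_E$ be a torsion-free open pro-$p$ subgroup. The stack $\cQ_\theta(E)/U$ is \'etale over $\cQ_\theta$, hence suave over $*$. It is cohomologically proper by Lemma~\ref{proper} and (F4). By (F2), the Frobenius module $R\Gamma(\cQ_\theta(E)/U,\chi\otimes_{\F_p}\cO^+/p)$ is dualizable. By (F5), it is the base change of $R\Gamma_{\text{\'et}}(\cQ_\theta(E)/U,\chi)$, and the latter complex is perfect.

Thus $H^*(U,\pi_{E,\theta})$ is finite-dimensional. This is equivalent to the first assertion \cite[Corollary 4.12]{SS}. The second follows by taking the direct limit over $U$.
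\end{proof}

\subsection{Vanishing for almost all degrees}

\begin{prop}\label{finite}
If $\rho$ is generic and $E$ is semistable, then $\pi_{E,\theta}=0$ for all but finitely many $\theta$.
\end{prop}
\begin{proof}
Let $\cS$ be the stack of chains $M_1\to\dots\to M_{n-1}\to E$ with the same ranks and degrees as in $\cQ_\theta(E)$, but with arbitrary maps. It contains $\cQ_\theta(E)$ as an open substack, and $\chi$ extends to it by the same formula.

We use the following observation. Suppose that a stack $\mathcal B$ classifies a chain $J_1\to\dots\to J_{n-1}$ of ranks $r_k\le k$, not all zero, together with independent further data. Let $F$ be the tensor product of $\bigotimes_k(\chi_k/\chi_{k+1})(\det J_k)$, a twist, and a sheaf depending only on the further data. Then $R\Gamma_c(\mathcal B,F)=0$. Indeed, for $z\in K^\times$, scaling the $J_k$ by $z^{p-1}$ is an automorphism of the identity of $\mathcal B$. It therefore acts trivially on $R\Gamma_c(\mathcal B,F)$. It acts trivially on any twist, so by genericity it acts on $F$ by a scalar in $\F^\times\setminus\{1\}$ for some $z$.

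We first show that $R\Gamma_c(\cS,\chi)=R\Gamma_c(\cQ_\theta(E),\chi)$. Using Lemma~\ref{flatten}, stratify the complement of $\cQ_\theta(E)$ by the ranks and degrees of the kernels $J_k=\ker(M_k\to E)$. Put $I_k=M_k/J_k$, so that $I_k\inj I_{k+1}$. Each stratum maps to the stack of pairs $(J_\bullet,I_\bullet)$. This map is a composite of base changes of the maps
\[
\bE(I_{k+1}^\vee\otimes J_{k+1})\to\bE(I_k^\vee\otimes J_{k+1}),
\]
because $M_{k+1}$ is an extension of $I_{k+1}$ by $J_{k+1}$ whose restriction to $I_k$ is prescribed by $M_k$. Refine the stratification of the base by applying Lemma~\ref{flatten} to $I_{k+1}^\vee\to I_k^\vee$. Then, v-locally, each of these maps is a torsor under some $\bE(V)$ followed by affine bundles. By Lemma~\ref{acyclic}, the pushforward of $\one$ is a twist. The observation shows that the stratum contributes nothing.

We now show that $R\Gamma_c(\cS,\chi)=0$ for almost all $\theta$. Stratify $\cS$ by the Harder--Narasimhan polygons of the $M_k$. The bundles $M_1,\dots,M_n=E$ have at most $n^2$ slopes in total. So for $\theta$ outside a finite set, on every stratum two consecutive slopes differ by more than $2d$. Let $M_k^+\subset M_k$ be the part above this gap, and let $M_k^-$ be the quotient. The maps of the chain preserve $M_\bullet^+$, so the stratum maps to the stack of pairs $(M_\bullet^+,M_\bullet^-)$. The fibres are
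\[
\prod_k\bH(\Hom(M_k^-,M_{k+1}^+))\Big/\prod_k\bH(\Hom(M_k^-,M_k^+)).
\]
By Corollary~\ref{BCsuave}(b) and Lemma~\ref{acyclic}, the pushforward of $\one$ is again a twist. Since $E$ is semistable, one of the two chains $M_\bullet^\pm$ has last term $0$. The observation applies to that chain.
\end{proof}

\section{Hecke operators}

In this section we prove Theorem~\ref{main2}. Let $\mathsf T\colon\cD(\Bun_n)\to\cD(\Bun_n\times\Div^1)$ be the standard Hecke operator. The fibre of $\mathsf TF$ at $(E,x)$ is the cohomology of $F$ on the projective space of elementary modifications $E'\inj E$ at $x$. Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$.

\begin{thm}\label{hecke}
We have $\mathsf T\Eis_\theta\simeq\bigoplus_{k=1}^n\Eis_{\theta-e_k}\boxtimes\,\rho_k$. Hence $\Eis=\bigoplus_\theta\Eis_\theta$ satisfies $\mathsf T\Eis\simeq\Eis\boxtimes\,\rho$.
\end{thm}

For a character $\eta$, define $\mathsf I_\eta\colon\cD(\Bun_{n-1})\to\cD(\Bun_n)$ as follows: pull back to the stack of maps $M\inj E$, tensor with $\eta(\det E\otimes\det M^{-1})$, and push forward. Then
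\begin{equation}\label{iterate}
\bigoplus_\theta\Eis_\theta[-2h(\theta)]=\mathsf I_{\chi_n}\cdots\mathsf I_{\chi_1}(\one).
\end{equation}
The next lemma is a sheaf version of a special case of the projectivization formula of \cite{Jia}.

\begin{lem}\label{flip}
Let $u\colon V'\to V$ be a map of bundles of ranks $n-1$ and $n$ on an untilt $x$ of $S$. Let $f\colon P\to S$ classify hyperplanes $H\subset V$ containing $\im u$. Let $f'\colon P'\to S$ classify lines $\ell\subset V'$ killed by $u$. Then
\[
f_*\one\simeq\one\oplus\bigl(\omega(x)^{-1}\otimes f'_*\one[-2]\bigr).
\]
\end{lem}
\begin{proof}
Inside $\mathbb P(V')\times_SP$, the space $P'\times_SP$ is the zero locus of the section $u$ of $\Hom(\ell,H)$, a bundle of rank $n-1$. Pull back from $P'$ to this zero locus, apply the Thom class, and take the trace along $\mathbb P(V')$, which has dimension $n-2$. This defines a map $\omega(x)^{-1}\otimes f'_*\one[-2]\to f_*\one$, compatibly with base change. We add to it the unit $\one\to f_*\one$.

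To check that the sum is an isomorphism, we may stratify $S$ and work locally. So we may assume that $u$ is a constant matrix with kernel of dimension $t$. Then $P'=\mathbb P^{t-1}$ and $P=\mathbb P^t$; let $\alpha$ and $\beta$ be their hyperplane classes. The excess bundle is $\Hom(\ell,H/\im u)$. So for $0\le j<t$, our map sends $\alpha^j$ to $c_{j+1}(H/\im u)=(-\beta)^{j+1}$. Together with $1$, these classes form a basis of the cohomology of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hecke}]
Given $M\inj E$ and $x$, apply Lemma~\ref{flip} to $M|_x\to E|_x$. The space $P$ classifies the elementary modifications $E'\inj E$ which contain $M$. The space $P'$ classifies the elementary modifications $M\inj M'$ which are contained in $E$. Moreover
\[
\det E'\otimes\det M^{-1}=(\det E\otimes\det M^{-1})(-x)=\det E\otimes\det M'^{-1}.
\]
Therefore
\[
\mathsf T\mathsf I_\eta F\simeq\bigl(\eta(x)\otimes\mathsf I_\eta F\bigr)\oplus\bigl(\omega(x)^{-1}\otimes\mathsf I_\eta\mathsf TF[-2]\bigr).
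\]
Apply this repeatedly to \eqref{iterate}. In the $k$-th resulting summand, the degrees of $M_k,\dots,M_n$ go up by one, so $\theta$ becomes $\theta-e_k$. The extra factor is
\[
(\chi_k\omega^{k-n})(x)[-2(n-k)]=\rho_k(x)[-2(n-k)].
\]
Since $h(\theta-e_k)=h(\theta)-(n-k)$, the theorem follows.
\end{proof}

The maps in this section respect Frobenius. By (F5), the isomorphism therefore holds for the underlying $\F$-complexes at semistable points. Every elementary modification $E'\inj\cO(1/n)$ is trivial, and the stalk of $\mathsf T$ at $\cO(1/n)$ is Scholze's functor \cite{Sch2,HaM}. This gives the last assertion of Theorem~\ref{main2}.

\section{Multivariate $(\varphi,\Gamma)$-modules}

In this section we prove Theorem~\ref{main3}. The induction on $n$ leaves the locus of trivial bundles, so we first extend the functor $\bD$ to sheaves on $\Bun_n$.

\subsection{Whittaker coefficients}

\begin{defn}
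Let $x_1,\dots,x_m\in\Div^1(S)$ be pairwise disjoint. Let $\lambda=(\lambda_1,\dots,\lambda_m)$ be a tuple of dominant weights of $\GL_n$. Put
\[
L_i=\Omega^{\otimes(n-i)}\Bigl(-\sum_j\lambda_{j,i}x_j\Bigr),\qquad D_i=\sum_j(\lambda_{j,i}-\lambda_{j,i+1})x_j .
\]
Let $s_i$ be the inclusion $\Hom(L_{i+1},L_i)=\Omega(-D_i)\to\Omega$. Let $\cN_\lambda\to S$ classify bundles $E$ with a flag of subbundles $E_\bullet$ and isomorphisms $E_i/E_{i-1}\simeq L_i$. Let $\Psi_i$ be the line bundle $\Psi_{s_i}$ evaluated on the extension $E_{i+1}/E_{i-1}$. For $F\in\cD(\Bun_n)$, define
\[
W_\lambda(F)=R\Gamma_c(\cN_\lambda,F\otimes\Psi_1\otimes\dots\otimes\Psi_{n-1})\in\cD(S).
\]
\end{defn}

\begin{rmk}\label{WisD}
Suppose that $\lambda$ is as in Theorem~\ref{main3}. Then $L_n=\cO$ and all the $L_i$ have degree $0$. After trivializing the $L_i$, we have $\cN_\lambda=S\times BN$, and each $s_i$ becomes a nonzero point of $\bH(\Omega)=\Hom_{\Qp}(K,\tG)$. The line bundle $\bigotimes\Psi_i$ is the generic character of $N$ with components $s_i$. By (F4) and Theorem~\ref{admissible}, the sheaf $W_\lambda(\Eis_\theta)$ is then the pullback of the sheaf $\bD(\pi_\theta)$ defined by \eqref{defD}.
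\end{rmk}

For a tuple $\mu$ of weights of $\GL_{n-1}$, write $\mu\prec\lambda$ if $\lambda_{j,i}\ge\mu_{j,i}\ge\lambda_{j,i+1}$ for all $i$ and $j$. In that case put $c_j=\sum_i i(\mu_{j,i}-\lambda_{j,i+1})$. Write $|\cdot|$ for the sum of the entries of a weight.

\begin{prop}\label{branch}
Let $F\in\cD(\Bun_{n-1})$ be supported on a single component. Then $W_\lambda(\mathsf I_\eta F)$ has a finite filtration whose graded pieces are
\[
W_\mu(F)\otimes\bigotimes_j\bigl(\eta^{|\lambda_j|-|\mu_j|}\omega^{-c_j}\bigr)(x_j)[-2c_j]\qquad(\mu\prec\lambda).
\]
If all entries of the $\lambda_j$ lie in $\{0,1\}$, it is the direct sum of these pieces.
\end{prop}
\begin{proof}
We must compute $R\Gamma_c$ on the stack of pairs $(E_\bullet,M\inj E)$, with $E_\bullet\in\cN_\lambda$ and $M$ of rank $n-1$ and fixed degree. By Lemma~\ref{flatten}, we can stratify it by the ranks and degrees of the sheaves $M_i=M\cap E_i$. On a stratum, exactly one of the quotients $L_i'=M_i/M_{i-1}$ is zero, say $L'_k$. The others are line bundles $L'_i\inj L_i$ of fixed total degree, so there are finitely many strata.

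Fix a stratum. Let $\cY_1$ classify the subsheaves $L'_i\subset L_i$ together with a filtered bundle $M$ having these graded pieces. Let $\cY_i$ classify in addition $E_1\subset\dots\subset E_i$ and the filtered map $M_i\to E_i$. Then $\cY_n$ is the stratum. We push forward along $\cY_{i+1}\to\cY_i$ for $i=n-1,\dots,1$ in turn. At each step the sheaf will be $\Psi_i$ tensored with a pullback from $\cY_i$.

Put $V=\Hom(L_{i+1},E_i)$, and let $s$ be the composite $V\twoheadrightarrow\Omega(-D_i)\to\Omega$. If $i+1=k$, then $\cY_{i+1}=\bE(V)$ over $\cY_i$, and the pushforward vanishes by Proposition~\ref{orth}(b).

Otherwise, write $L'_{i+1}=L_{i+1}(-A_i)$. The bundle $E_{i+1}$ is an extension of $L_{i+1}$ by $E_i$ whose restriction to $L'_{i+1}$ is identified with the pushout of $M_{i+1}$. So $\cY_{i+1}\to\cY_i$ is a base change of $\bE(V)\to\bE(V(A_i))$. By Proposition~\ref{orth}(a), the pushforward is supported where $A_i\le D_i$. Since the $x_j$ are disjoint, this locus is the disjoint union of the loci
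\[
A_i=\sum_j(\mu_{j,i}-\lambda_{j,i+1})x_j,\qquad\lambda_{j,i}\ge\mu_{j,i}\ge\lambda_{j,i+1}.
\]
On such a locus, $\Psi_i$ is obtained by pushing out the extension $M_{i+1}$ along
\[
M_i\to L_i'\to L_i\to L'_{i+1}\otimes\Omega .
\]
In particular it is pulled back from $\cY_1$. The bundle $V$ has rank $i$, so each point $x_j$ of $A_i$, counted with multiplicity, contributes a factor $\omega(x_j)^{-i}[-2i]$. This is also pulled back from $\cY_1$, so we can pass to the next step.

It follows that only the strata with $k=1$ contribute. On them we end with
\[
L'_{i+1}=\Omega^{\otimes(n-1-i)}\Bigl(-\sum_j\mu_{j,i}x_j\Bigr)
\]
for some $\mu\prec\lambda$. The corresponding locus in $\cY_1$ is $\cN_\mu$. There $\Psi_1$ is trivial, and $\Psi_2,\dots,\Psi_{n-1}$ become the line bundles used to define $W_\mu$. Finally,
\begin{equation}\label{det}
\det E\otimes\det M^{-1}=\Omega^{\otimes(n-1)}\Bigl(-\sum_j(|\lambda_j|-|\mu_j|)x_j\Bigr),
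\end{equation}
and $\eta(\Omega)$ is constant. This gives the filtration.

The union of the strata with $k=1$ is open. It maps to some $S\times\Div^a$ by the divisor of $M\inj E/E_1$, which is $\sum_iA_i$. Push forward to $S\times\Div^a$ first. The piece indexed by $\mu$ is supported on a section determined by the integers $|\mu_j|$, and different tuples of integers give disjoint sections. If the entries of $\lambda_j$ lie in $\{0,1\}$, then $|\mu_j|$ determines $\mu_j$. The pieces then have disjoint closed supports, so the filtration splits.
\end{proof}

\begin{thm}\label{CS}
Let $\lambda$ be as in Theorem~\ref{main3}. Then $W_\lambda(\Eis_\theta)$ is concentrated in degree $0$. It is a successive extension of the characters of $G_K^m$ which occur in the weight $\theta$ part of $\boxtimes_jV_{\lambda_j}(\rho)\otimes\omega^{b(\lambda_j)}$, counted with multiplicity. If the $\lambda_j$ are fundamental, it is their direct sum.
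\end{thm}
\begin{proof}
Apply Proposition~\ref{branch} repeatedly to \eqref{iterate}. The graded pieces are indexed by the choices, for each $j$, of a Gelfand--Tsetlin pattern $\lambda_j=\lambda_j^{(n)}\succ\dots\succ\lambda_j^{(1)}$. These patterns index a weight basis of $V_{\lambda_j}$, the weight $w_j$ having entries $w_{j,k}=|\lambda_j^{(k)}|-|\lambda_j^{(k-1)}|$. By \eqref{det}, a piece belongs to $\Eis_\theta$ exactly when $\sum_jw_j=\theta$.

At a single step we have $c_j=b(\mu_j)+|\mu_j|-b(\lambda_j)$. Summing over all the steps gives
\[
C_j=\sum_k(n-k)w_{j,k}-b(\lambda_j).
\]
So the character at $x_j$ is
\[
\omega^{-C_j}\prod_k\chi_k^{w_{j,k}}=\omega^{b(\lambda_j)}\prod_k\rho_k^{w_{j,k}} .
\]
Since $\sum_j\lambda_j=d\delta$, we have
\[
\sum_jC_j=\sum_k(n-k)\bigl(\theta_k-(k-1)d\bigr)=h(\theta).
\]
Thus the shift cancels the one in the definition of $\Eis_\theta$. If the $\lambda_j$ are fundamental, then all entries of the patterns lie in $\{0,1\}$, so the filtration splits at every step.
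\end{proof}

By Remark~\ref{WisD}, this proves Theorem~\ref{main3}.

\subsection{Supersingular constituents}

\begin{cor}\label{supersingular}
Extend scalars to $\overline{\F}_p$.
\begin{enumerate}
\item[(a)] Suppose that $\theta$ has different multiplicities in $V_{d\delta}$ and in $\bigotimes_{i=1}^{n-1}(\bigwedge^i\F^n)^{\otimes d}$. Then $H^*(\pi_\theta)$ has an irreducible subquotient which occurs in no principal series. In particular, for $n=2$ and $0<k<d$, the cohomology of $\pi_{(k,d-k)}$ has a supersingular subquotient.
\item[(b)] For $\GL_3(\Qp)$, the cohomology of $\pi_{(1,1,1)}$ has a supersingular subquotient.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\psi$ range over the generic characters defined over geometric points $\Spa C'$. Measure $\cO_{C'}/p$-modules by normalized length, so that a free module has length equal to its rank. Call a representation $\sigma$ \emph{uniform} if $\bD(\sigma)_\psi$ lies in degree $0$ and its length is independent of $\psi$. This property is stable under extensions and increasing unions.

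Every admissible representation has a transfinite increasing filtration with irreducible quotients. So if all the irreducible subquotients of $H^*(\pi_\theta)$ were uniform, the rank of $\bD(\pi_\theta)_\psi$ would be independent of $\psi$. Apply Theorem~\ref{main3} with $m=1$, and then with fundamental weights. This shows that both multiplicities in (a) occur as ranks. For $n=2$ they are $1$ and $\binom dk$, and in (b) they are $2$ and $3$. It therefore suffices to show that the representations we wish to exclude are uniform.

Let $N'\subset N$ be a subgroup generated by root groups, with $\psi|_{N'}\ne1$. Then $R\Gamma_c(BN',\psi)=0$. To see this, filter $N'$ by normal subgroups with quotients $\Qp$. The first quotient on which $\psi$ is nontrivial gives zero, as in the last paragraph of the proof of Lemma~\ref{basic}. Hence only the open cell contributes in the Bruhat filtration of a parabolic induction, and its contribution is $\bD$ of the inducing representation.

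For a principal series, the graded pieces of the Bruhat filtration are irreducible representations of the Borel subgroup \cite{Vig}. So every subquotient is uniform, which proves (a).

By \cite{Her}, the remaining nonsupersingular irreducible representations of $\GL_3(\Qp)$ are induced from a character and a supersingular representation $\sigma$ of $\GL_2(\Qp)$. Let $\widetilde D$ be the rank two $(\varphi,\Gamma)$-module of $\sigma$ over the completed perfection of $\overline{\F}_p(\!(X)\!)$. As a representation of the unipotent subgroup, $\sigma\simeq\widetilde D/\widetilde D^+$ \cite[\S II.2]{Col}. The element $X$ is invertible on $\widetilde D$ and nilpotent on $(\cO_{C'}/p)(\psi)$. So $\bD(\sigma)_\psi$ is the base change of the lattice $\widetilde D^+$ to $\cO_{C'}/p$. This lies in degree $0$ and has length $2$, which proves (b).
\end{proof}

\section{Future directions}\label{future}

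We close with some questions left open by this work.
\begin{itemize}
\item Show that for generic $\rho$, the complex $\pi_\theta$ is concentrated in degree $0$ and vanishes unless $\theta$ is a weight of $V_{d\delta}$. Determine whether it is irreducible. For $\GL_3(\Qp)$ there are seven such weights.
\item Prove the functional equation, which should say that $\pi(\rho)$ does not depend on the order of the $\rho_k$.
\item Compare $\pi(\rho)$ with Hecke eigenspaces in completed cohomology.
\item Compare $\bD$ with the functors of \cite{Br,Zab}. For $K=\Qp$, Breuil's functor uses a character on the small diagonal. There Theorem~\ref{main3} gives $V_\delta(\rho)$, which for $n\ge3$ is smaller than the tensor product $\bigotimes_i\bigwedge^i\rho$ appearing in \cite{BHHMS}.
\item Deform the construction to nonsplit upper triangular $\rho$, and to $p$-adic coefficients using \cite{ALM}. For irreducible $\rho$, the line bundle $\Psi$ should make it possible to imitate Laumon's construction of cuspidal eigensheaves.
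\end{itemize}

\end{document}
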